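# Irrational Hilbert series for invariants of a linear group and for first integrals of homogeneous vector fields

Claude

*Autonomous unpublished manuscript*

## 0. Introduction

In 1890, Hilbert proved that the classical rings of invariants are finitely generated, and that the generating function counting the linearly independent invariants of each degree, now called the Hilbert series, is rational. Both statements hold for every reductive linear group, and Weitzenböck [W] showed that they hold for the additive group $\mathbb C$. Hilbert's fourteenth problem asks whether the first statement holds for all linear groups, and Nagata [N] found that it does not. The dimension of linear counterexamples was later lowered to 18 by Steinberg [St], to 13 by Tanimoto [T], and to 11 by Freudenburg [F]. Roberts [R] and Daigle–Freudenburg [DF] gave counterexamples which are rings of first integrals of a single polynomial vector field.

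These examples do not by themselves decide the second statement, since a graded ring which is not finitely generated may have a rational Hilbert series. Here we show that the second statement fails too. We construct a linear action of the additive group $\mathbb C^5$ on $\mathbb C^{10}$ and compute the Hilbert series of its invariants exactly. The series has the unit circle as a natural boundary (Theorem 1.1.5). We know of no earlier linear group with an irrational Hilbert series, and of no earlier linear counterexample to the fourteenth problem in dimension less than 11. In dimension at most 5 the series is always rational (Corollary 1.1.9). We do not decide dimensions 6 to 9.

For the polynomial first integrals of a homogeneous vector field on $\mathbb C^N$, we determine the critical dimension: the Hilbert series is rational for all such fields if and only if $N\le4$ (Theorem 1.2.1).

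Several ideas come from earlier work. Interpreting invariants of a unipotent group as sections of line bundles goes back to Nagata (see also Mukai [Mu] and Doran–Giansiracusa [DG]). Using an irrational boundary of an ample cone to produce irrational asymptotics is due to Cutkosky ([C1], [CS]), and K3 surfaces without rational curves serve this purpose in [C2] and [K]. The construction of plane bundles from double covers is Schwarzenberger's [Sc]. Our positive results adapt the solution of Zariski's Riemann–Roch problem by Cutkosky and Srinivas [CS].

We state the results in §1. In §2 we attach a ring of invariants to a vector bundle on $\mathbb P^2$, and in §3 we construct the bundle we need. The Hilbert series is computed in §4, and the proofs are completed in §§5–7. For standard facts on regularity, vanishing theorems and Zariski decompositions, see [L].

## 1. Hilbert series of rings of invariants

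### 1.1. Linear groups

Polynomial rings are graded by total degree. The Hilbert series of a graded subalgebra $R=\bigoplus R_n$ of $\mathbb C[x]=\mathbb C[x_1,\dots,x_N]$ is
$$H_R(t)=\sum_{n\ge0}(\dim R_n)\,t^n.\tag{1.1.1}$$
Throughout the paper,
$$\theta=\sqrt{11}-3,\qquad q(k,a)=a^2+6ak-2k^2+2,\tag{1.1.2}$$
and, with $k$ and $a$ running over integers,
$$\Phi(t)=\frac1{1-t^{10}}\bigg(\frac1{(1-t)^3}+\sum_{k\ge1}\ \sum_{a>\theta k}q(k,a)\,t^{5k+a}\bigg).\tag{1.1.3}$$
A $7\times5$ matrix $A(v)$ of linear forms in $v\in\mathbb C^3$ defines a linear action of $\mathbb C^5$ on $\mathbb C^3\times\mathbb C^7$ by
$$s\cdot(v,w)=(v,\;w+A(v)s).\tag{1.1.4}$$

**Theorem 1.1.5.** *There is a matrix $A(v)$ such that the ring $R$ of invariants of (1.1.4) has Hilbert series $\Phi(t)$. We have*
$$\dim R_n=\frac{11\sqrt{11}-29}{2940}\,n^4+O(n^3),\tag{1.1.6}$$
*and the unit circle is a natural boundary for $\Phi$. In particular, $\Phi$ is neither rational nor algebraic, and it satisfies no nontrivial linear differential equation with polynomial coefficients.*

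A finitely generated graded algebra has a rational Hilbert series, so we obtain the following.

**Corollary 1.1.7.** *There is a ten-dimensional linear representation of $\mathbb C^5$ whose ring of invariants is not finitely generated.*

We denote the field of fractions of $R$ by $\operatorname{Frac}R$. Rings of small transcendence degree behave differently.

**Theorem 1.1.8.** *Let $R\subset\mathbb C[x]$ be a graded subalgebra such that $R=\mathbb C[x]\cap\operatorname{Frac}R$. If $R$ has transcendence degree at most 3, then $H_R$ is rational.*

**Corollary 1.1.9.** *If $N\le5$, the ring of invariants of every subgroup of $GL_N(\mathbb C)$ has a rational Hilbert series.*

### 1.2. Homogeneous vector fields

A vector field $X=\sum p_i\,\partial/\partial x_i$ is *homogeneous of degree $d$* if the $p_i$ are forms of degree $d$. Its polynomial first integrals form a graded algebra, denoted by $\ker X$.

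**Theorem 1.2.1.**

(a) *If $N\le4$, then $\ker X$ has a rational Hilbert series for every homogeneous vector field $X$ on $\mathbb C^N$.*

(b) *If $N\ge5$, there is a homogeneous vector field $X$ of degree 6 on $\mathbb C^N$ such that the unit circle is a natural boundary for the Hilbert series of $\ker X$. For $N=5$, the homogeneous first integrals of this field have degrees divisible by 21, and*
$$\dim(\ker X)_{21m}=\Big(3+\frac{11\sqrt{11}}{12}\Big)m^3+O(m^2).\tag{1.2.2}$$

In a few more variables, the field can be taken locally nilpotent, or of degree two.

**Theorem 1.2.3.** *The graded algebra $R$ of Theorem 1.1.5 is isomorphic to each of the following:*

(i) *the kernel of a vector field on $\mathbb C^3\times\mathbb C^3$ of the form*
$$\delta=f_1(v)\frac{\partial}{\partial w_1}+f_2(v)\frac{\partial}{\partial w_2}+f_3(v)\frac{\partial}{\partial w_3},\tag{1.2.4}$$
*where the $f_i$ are ternary quintics;*

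(ii) *the kernel of a homogeneous quadratic vector field on $\mathbb C^{10}$.*

By contrast, Khoury [Kh] proved that (1.2.4) has a finitely generated kernel when the $f_i$ are monomials. The degree in (ii) is the smallest possible, because the theorems of Hilbert and Weitzenböck imply that a linear vector field has a finitely generated kernel.

## 2. Invariants attached to a vector bundle on the plane

Let $E$ be a vector bundle on $\mathbb P^2$, and set
$$R(E)=\bigoplus_{k\ge0}\ \bigoplus_{j\in\mathbb Z}H^0\big(\mathbb P^2,(\operatorname{Sym}^kE^*)(j)\big).\tag{2.1}$$
We give the displayed summand bidegree $(j,k)$ and degree $j+k$. If $\mathbb E$ is the total space of the pullback of $E$ to $\mathbb C^3\setminus\{0\}$, then $R(E)$ is the ring of regular functions on $\mathbb E$.

Let $W\subset H^0(\mathbb P^2,E)$ be a subspace which generates $E$ outside a finite set. Let $U\subset\mathbb C^3\setminus\{0\}$ be the set of $v$ for which the evaluation map $W\to E_{[v]}$ is onto, and let $W_v$ denote its kernel.

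**Proposition 2.2.** *The algebra $R(E)$ is isomorphic to the algebra of polynomials $F$ on $\mathbb C^3\times W$ such that*
$$F(v,w+w')=F(v,w)\qquad(v\in U,\ w\in W,\ w'\in W_v).\tag{2.3}$$
*Elements of bidegree $(j,k)$ correspond to polynomials of degree $j$ in $v$ and degree $k$ in $w$.*

*Proof.* Evaluation is a surjective map of vector bundles $U\times W\to\mathbb E|_U$, so it splits locally in the Zariski topology. Pullback therefore identifies the regular functions on $\mathbb E|_U$ with the regular functions on $U\times W$ satisfying (2.3). The complement of $U$ in $\mathbb C^3$ has codimension at least two. Hence regular functions extend uniquely from $\mathbb E|_U$ to $\mathbb E$, and from $U\times W$ to $\mathbb C^3\times W$. Evaluation is linear in $w$ and unchanged when $v$ is rescaled, which gives the statement on degrees. ∎

## 3. A vector bundle from a K3 double plane

We use two results on K3 surfaces.

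1. Every even lattice of signature $(1,1)$ is the Picard lattice of a projective K3 surface ([Mo, Corollary 2.9]).
2. On a K3 surface containing no curve of self-intersection zero, every ample line bundle is generated by its sections ([SD]).

Fix a K3 surface $S$ with
$$\operatorname{Pic}S=\mathbb ZH\oplus\mathbb ZM,\qquad (bH+cM)^2=2(b^2-11c^2).\tag{3.1}$$
We choose the sign of $H$ so that it lies in the same component of $\{D^2>0\}$ as the ample classes.

**Lemma 3.2.** *Let $D=bH+cM\ne0$. If $b>\sqrt{11}\,|c|$, then $D$ is ample, $h^1(D)=0$, and $h^0(D)=b^2-11c^2+2$. Otherwise $h^0(D)=0$.*

*Proof.* The form $b^2-11c^2$ has no nontrivial integer zero. It does not take the value $-1$, because $-1$ is not a square modulo 11. An irreducible curve $C\subset S$ has $C^2\ge-2$ by adjunction, and hence $C^2>0$. So every nonzero effective class lies in the convex cone $b>\sqrt{11}\,|c|$.

Any two classes in this cone have positive intersection. By Nakai's criterion, all integral classes in it are ample. The remaining claims follow from Kodaira vanishing and the formula $\chi(D)=2+D^2/2$. ∎

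In particular, $H$ is ample and generated by its three independent sections, and $H^2=2$. It defines a finite flat map $\pi:S\to\mathbb P^2$ of degree two. We set
$$L=\mathcal O_S(4H+M),\qquad E=\pi_*L.\tag{3.3}$$
Thus $E$ is a vector bundle of rank two, and $H^i(\mathbb P^2,E(j))=H^i(S,(4+j)H+M)$.

**Proposition 3.4.** *There is an exact sequence of vector bundles*
$$0\longrightarrow\mathcal O(-1)^{5}\overset{A}{\longrightarrow}\mathcal O^{7}\longrightarrow E\longrightarrow0.\tag{3.5}$$
*In particular, $\det E=\mathcal O(5)$ and $E^*\cong E(-5)$.*

*Proof.* Lemma 3.2 gives $h^0(E)=7$, and $h^0(E(j))=0$ for $j<0$. Together with Serre duality on $S$, it gives $h^2(E(-1))=h^2(E(-2))=0$. Since $\chi(3H+M)=0$, we also have $h^1(E(-1))=0$.

So $E$ is $0$-regular. By Mumford's theorem, the evaluation map $\mathcal O^7\to E$ is onto, and so is $H^0(\mathcal O(j)^7)\to H^0(E(j))$ for $j\ge0$. For $j<0$ the target of the latter map is zero.

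The kernel $\mathcal K$ of evaluation therefore satisfies $H^1(\mathcal K(j))=0$ for all $j$. By Horrocks' splitting criterion, $\mathcal K=\bigoplus_{i=1}^5\mathcal O(-d_i)$. Since $H^0(\mathcal K)=0$, each $d_i\ge1$. Since $H^2(\mathcal K(-1))\cong H^1(E(-1))=0$, each $d_i\le1$. ∎

## 4. An explicit computation of the Hilbert series

Let $E$ be given by (3.3), and let $p:Y=\operatorname{Proj}(\operatorname{Sym}E)\to\mathbb P^2$. Write $\xi$ for the tautological class and $h$ for the pullback of a line. Then $K_Y=-2\xi+2h$, because $\det E=\mathcal O(5)$.

The surjection $\pi^*E\to L$ defines a map $S\to Y$, under which $\xi$ and $h$ pull back to $4H+M$ and $H$. This map is a closed embedding. Indeed, locally over $\mathbb P^2$ we may trivialize $L$ and choose a basis $1,\tau$ of $\pi_*\mathcal O_S$, and the map is then $[1:\tau]$.

Since $S$ has degree two over $\mathbb P^2$, its class is $2\xi+ch$ for some $c$. Adjunction gives $(c+2)H=K_S=0$. Therefore, with $\eta=\xi-h$,
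$$S\sim2\eta,\qquad \eta|_S=3H+M.\tag{4.1}$$

Write $\mathcal O(k,a)=\mathcal O_Y(k\eta+ah)$ and $r(k,a)=h^0(Y,\mathcal O(k,a))$. For $k\ge0$,
$$p_*\mathcal O(k,a)=(\operatorname{Sym}^kE)(a-k)=(\operatorname{Sym}^kE^*)(4k+a).\tag{4.2}$$
Thus $r(k,a)$ is the dimension of the summand of $R(E)$ of bidegree $(4k+a,k)$. This summand has degree $5k+a$.

**Proposition 4.3.** *We have $r(-1,a)=0$ for all $a$. Also $r(0,a)=\binom{a+2}2$ for $a\ge0$, and $r(0,a)=0$ for $a<0$. For $k\ge1$,*
$$r(k,a)-r(k-2,a)=\begin{cases}q(k,a),&a>\theta k,\\0,&a<\theta k.\end{cases}\tag{4.4}$$

*Proof.* All cohomology groups of $\mathcal O(-1,a)$ vanish, since this bundle has degree $-1$ on the fibres of $p$. The cohomology of $\mathcal O(0,a)$ is that of $\mathcal O_{\mathbb P^2}(a)$. This gives the initial values, and shows that $H^1(\mathcal O(k,a))=0$ for $k=-1,0$.

For $k\ge1$, (4.1) gives the exact sequence
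$$0\to\mathcal O(k-2,a)\to\mathcal O(k,a)\to\mathcal O_S\big((3k+a)H+kM\big)\to0.\tag{4.5}$$
If $a<\theta k$, then $3k+a<\sqrt{11}\,k$. The last sheaf has no sections by Lemma 3.2, which proves the second case of (4.4).

If $a>\theta k$, the last sheaf has $h^1=0$ and
$$h^0=(3k+a)^2-11k^2+2=q(k,a).$$
Fix $a>0$. Induction on $k$ in steps of two, using (4.5), shows that $H^1(\mathcal O(k,a))=0$ for $-1\le k<a/\theta$. Hence (4.5) is exact on global sections for $1\le k<a/\theta$, which proves the first case. ∎

Multiplying (4.4) by $t^{5k+a}$, summing, and adding the terms with $k=0$, we obtain
$$H_{R(E)}(t)=\Phi(t).\tag{4.6}$$

We shall pass from growth rates to analytic behaviour as follows.

**Lemma 4.7.** *Let $c_n$ be integers with $c_n\sim\gamma n^d$, where $d\ge0$ is an integer and $\gamma$ is irrational. Then the unit circle is a natural boundary for $F(t)=\sum c_nt^n$.*

*Proof.* The radius of convergence is 1, and $(1-t)^{d+1}F(t)\to d!\,\gamma$ as $t\uparrow1$. A rational function with rational Taylor coefficients belongs to $\mathbb Q(t)$. If $F$ were rational, this limit would therefore be a rational number, which it is not. By the Pólya–Carlson theorem [Ca], a power series with integer coefficients and radius of convergence 1 either is rational or has the unit circle as a natural boundary. ∎

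## 5. Proofs of Theorems 1.1.5 and 1.2.3

*Proof of Theorem 1.1.5.* Take the matrix $A$ from (3.5), and apply Proposition 2.2 with $W=H^0(E)=\mathbb C^7$. Here $U=\mathbb C^3\setminus\{0\}$ and $W_v=A(v)\mathbb C^5$, so (2.3) is invariance under (1.1.4). Thus $R\cong R(E)$ as graded algebras, and $H_R=\Phi$ by (4.6).

Write $(1-t^{10})\Phi(t)=\sum c_nt^n$. For $a=n-5k$ we have
$$q(k,a)=n^2-4nk-7k^2+2.$$
The condition $a>\theta k$ becomes $k<\kappa n$, where $\kappa=(\sqrt{11}-2)/7$. Consequently,
$$c_n=n^3\int_0^\kappa(1-4x-7x^2)\,dx+O(n^2)=\frac{22\sqrt{11}-58}{147}\,n^3+O(n^2).\tag{5.1}$$
Since $\dim R_n=c_n+c_{n-10}+c_{n-20}+\cdots$, the coefficient of $n^4$ in $\dim R_n$ is $1/40$ times the constant in (5.1). This is (1.1.6).

Lemma 4.7 gives the natural boundary. The last assertions follow because algebraic functions, and solutions of linear differential equations with polynomial coefficients, have only finitely many singular points. ∎

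*Proof of Theorem 1.2.3.* (i) The bundle $E$ is globally generated, and the $2\times3$ matrices of rank less than two have codimension two. So the pairs consisting of a point of $\mathbb P^2$ and a triple of sections not spanning $E$ there form a variety of the same dimension as $H^0(E)^3$. Hence three general sections $s_1,s_2,s_3$ generate $E$ outside a finite set.

Let $W$ be their span, and set
$$f_1=s_2\wedge s_3,\qquad f_2=s_3\wedge s_1,\qquad f_3=s_1\wedge s_2.$$
These are sections of $\det E=\mathcal O(5)$. For $v\in U$, the vector $(f_1,f_2,f_3)(v)$ is nonzero and spans $W_v$. Thus (2.3) is equivalent to $\delta F=0$, and Proposition 2.2 gives $\ker\delta\cong R(E)$.

(ii) Fix $v_0\ne0$, and choose a linear map $\ell:\mathbb C^7\to\mathbb C^5$ with $\ell A(v_0)=I$. Consider the quadratic field
$$\dot v=0,\qquad \dot w=A(v)\,\ell(w).\tag{5.2}$$
It is tangent to the orbits of (1.1.4), so every invariant is a first integral.

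On the orbit $w=w_0+A(v)s$, with $v\neq0$, the field is $\dot s=\ell(w_0)+\ell A(v)s$. For $v$ near $v_0$, the eigenvalues of $\ell A(v)$ have positive real part. All trajectories in the orbit then tend to the same point in negative time, so a polynomial first integral is constant on the orbit. Invariance thus holds for $v$ in an open set, and hence for all $v$. ∎

## 6. Proofs of Theorem 1.1.8 and Corollary 1.1.9

*Proof of Theorem 1.1.8.* Zariski [Z] proved that $K\cap\mathbb C[x]$ is finitely generated whenever $\mathbb C\subset K\subset\mathbb C(x)$ is a field of transcendence degree at most two. We may therefore assume that $R$ has transcendence degree three.

**Reduction to a divisor on a surface.** Let $K_0$ be the field of quotients of homogeneous elements of $R$ of equal degree. Let $e$ be the greatest common divisor of the degrees occurring in $R$, and let $T$ be a quotient of homogeneous elements which has degree $e$. Then $\operatorname{Frac}R=K_0(T)$, the field $K_0$ has transcendence degree two, and
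$$R_{en}=\{\phi T^n:\ \phi\in K_0,\ \operatorname{ord}_\Gamma(\phi T^n)\ge0\text{ for all }\Gamma\}.\tag{6.1}$$
Here $\Gamma$ runs over the prime divisors of $\mathbb P^{N-1}$, and $\operatorname{ord}_\Gamma$ is the exponent of the irreducible form defining $\Gamma$.

Choose a smooth projective surface $Z$ with function field $K_0$, and let $g:\mathbb P^{N-1}\dashrightarrow Z$ be the induced dominant map. Only finitely many $\Gamma$ are mapped to points, since $dg$ has rank less than two along each of them. A nontrivial restriction of a divisorial valuation to a subfield is a multiple of a divisorial valuation. After blowing up $Z$, we may thus assume that each $\Gamma$ dominates either $Z$ or a curve in $Z$.

If $\Gamma$ dominates $Z$, then $\operatorname{ord}_\Gamma$ is trivial on $K_0$. We have $\operatorname{ord}_\Gamma T\ge0$ because $R\ne\mathbb C$, so this $\Gamma$ imposes no condition in (6.1).

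If $\Gamma$ dominates a curve $C$, then $\operatorname{ord}_\Gamma=m_\Gamma\operatorname{ord}_C$ on $K_0$ for a positive integer $m_\Gamma$. For such a curve, put
$$d_C=\min\big\{\operatorname{ord}_\Gamma(T)/m_\Gamma:\ \Gamma\text{ dominates }C\big\}.$$
This is zero for all but finitely many $C$.

Only finitely many curves $C$ are dominated by no $\Gamma$, because the image of the locus where $g$ is smooth is open and dense. For each of them, extend $\operatorname{ord}_C$ to a $\mathbb Q$-valued valuation $\nu$ of $\mathbb C(x)$. If $\phi T^n$ is a polynomial, then $\nu(\phi T^n)\ge en\min_i\nu(x_i)$. We can therefore choose an integer $d_C$ such that $\operatorname{ord}_C\phi\ge-nd_C$ for all $n$ and all $\phi$ occurring in (6.1).

With the $\mathbb Q$-divisor $D=\sum d_CC$, we now have
$$R_{en}\cong H^0(Z,\lfloor nD\rfloor).\tag{6.2}$$
The divisor $D$ is big, since $R$ has transcendence degree three.

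**Periodicity.** This part follows [CS]. Let $D=P+P^-$ be the Zariski decomposition. The $\mathbb Q$-divisor $P$ is nef and big. Every effective $\mathbb Q$-divisor numerically equivalent to $nD$ contains $nP^-$, so we may replace $D$ by $P$ in (6.2).

Choose $r>0$ such that $P'=rP$ is integral. Fix $0\le i<r$ and put $G=\lfloor iP\rfloor$. It suffices to prove that $\sum_m h^0(mP'+G)\,t^m$ is rational.

The curves $C$ with $P\cdot C=0$ are finite in number and have negative definite intersection matrix. So there is an effective integral divisor $B$ supported on them such that $\Lambda=G-K_Z-B$ has positive degree on each of them. If there are no such curves, take $B=0$.

By Kodaira's lemma, some $m_0P'+\Lambda$ is linearly equivalent to an ample divisor plus an effective divisor. For $m\ge m_0$, the class $mP'+\Lambda$ is big, and it can be negative only on the finitely many components of that effective divisor. On each such component, either $P'$ or $\Lambda$ has positive degree. Hence $mP'+\Lambda$ is nef and big for large $m$.

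Kawamata–Viehweg vanishing now gives
$$h^0(Z,mP'+G)=\chi(Z,mP'+G-B)+h^0\big(B,\mathcal O_B(mP'+G)\big)\tag{6.3}$$
for large $m$. The first term is a polynomial in $m$.

The bundle $\mathcal O_B(P')$ has degree zero on every component of $B$, so it belongs to the algebraic group $\operatorname{Pic}^0(B)$. The function $\mathcal L\mapsto h^0(B,\mathcal L(G))$ on this group is upper semicontinuous, and hence bounded. We use the following form of the Skolem–Mahler–Lech theorem ([CS]; see also [BGT]): *if $u$ is an element of a commutative algebraic group over $\mathbb C$ and $\Sigma$ is a Zariski closed subset, then $\{m\ge0:u^m\in\Sigma\}$ is the union of a finite set and finitely many arithmetic progressions.*

It follows that the second term in (6.3) is eventually periodic in $m$. This proves rationality. ∎

*Proof of Corollary 1.1.9.* We may assume that the group $\mathcal G$ is Zariski closed and, by Noether's finiteness theorem, infinite. It then contains a closed subgroup $\mathcal G_1$ isomorphic to $\mathbb C$ or $\mathbb C^*$. The ring $\mathbb C[x]^{\mathcal G_1}$ is finitely generated, by the theorems of Weitzenböck and Hilbert, and has transcendence degree at most four.

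By Theorem 1.1.8, we need only consider the case where $\mathbb C[x]^{\mathcal G}$ has transcendence degree four. Then $\mathbb C[x]^{\mathcal G_1}$ is algebraic over the invariants of the identity component $\mathcal G^0$. Each of its elements has a finite $\mathcal G^0$-orbit, and is therefore fixed by $\mathcal G^0$. Thus $\mathbb C[x]^{\mathcal G^0}=\mathbb C[x]^{\mathcal G_1}$ is finitely generated. So is $\mathbb C[x]^{\mathcal G}$, since $\mathcal G/\mathcal G^0$ is finite. ∎

## 7. Proof of Theorem 1.2.1

Part (a) is clear for $X=0$. Otherwise $\ker X$ has transcendence degree at most $N-1\le3$, and Theorem 1.1.8 applies.

For (b), it suffices to treat $N=5$. Regarding the same field as a field on $\mathbb C^N$ only multiplies the Hilbert series by $(1-t)^{5-N}$.

We start from the field $\delta$ in (1.2.4), and identify $\ker\delta$ with $R(E)$ as in §5. After renumbering the $w_i$ and making a linear change in $v$, we may assume that $f_3\ne0$ and that $v_1$ does not divide $f_3$. Put
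$$\mathcal T=4\sum_{i=1}^3v_i\frac{\partial}{\partial v_i}-17\sum_{i=1}^3w_i\frac{\partial}{\partial w_i},\qquad R'=\ker\delta\cap\ker\mathcal T.\tag{7.1}$$
The field $f_3\mathcal T+21v_1\delta$ is tangent to the hyperplane $\Pi=\{w_3=v_1\}$. In the coordinates $(v,w_1,w_2)$ on $\Pi\cong\mathbb C^5$, its restriction is
$$X=4f_3\sum_{i=1}^3v_i\frac{\partial}{\partial v_i}+\sum_{i=1}^2\big(21v_1f_i-17f_3w_i\big)\frac{\partial}{\partial w_i},\tag{7.2}$$
which is homogeneous of degree 6.

**Lemma 7.3.** *Restriction to $\Pi$ is an isomorphism of graded algebras $R'\to\ker X$.*

*Proof.* Set $y_i=w_i-w_3f_i/f_3$ for $i=1,2$, and let $\mathcal B=\mathbb C[v,1/f_3,y_1,y_2]$. We have $\mathbb C[v,w,1/f_3]=\mathcal B[w_3]$, and $\delta$ acts on this ring as $f_3\,\partial/\partial w_3$. So $\mathcal B$ is the kernel of $\delta$ there.

Restriction maps $\mathcal B$ isomorphically onto $\mathbb C[v,w_1,w_2,1/f_3]$. Moreover, $\mathcal T$ preserves $\mathcal B$, and
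$$X(F|_\Pi)=f_3\,(\mathcal TF)|_\Pi\qquad(F\in\mathcal B).$$
Hence restriction maps $R'$ injectively into $\ker X$. Also, every element of $\ker X$ has the form $F|_\Pi$ with $F\in\mathcal B$ and $\mathcal TF=0$. It remains to show that such an $F$ is a polynomial.

Write $F=F_1/F_2$ in lowest terms. Then $F_2$ divides a power of $f_3$, so it is a form in $v$. Suppose that it has an irreducible factor $\varphi$. Since $F|_\Pi$ is a polynomial, $F_1$ vanishes on $\Pi\cap\{\varphi=0\}$.

We have $\mathcal TF_1=4(\deg F_2)F_1$. The zero set of $F_1$ is therefore invariant under $(v,w)\mapsto(\lambda^4v,\lambda^{-17}w)$ for $\lambda\in\mathbb C^*$. Taking $\lambda^{21}=w_3/v_1$ moves any point of $\{\varphi=0\}$ with $v_1w_3\ne0$ into $\Pi\cap\{\varphi=0\}$. These points are dense in $\{\varphi=0\}$, because $v_1$ does not divide $f_3$. Thus $\varphi$ divides $F_1$, a contradiction. ∎

The algebra $R'$ is the sum of the parts of $R(E)$ of bidegree $(17m,4m)$, for $m\ge0$. Such a part has degree $21m$ and, by (4.2), dimension $r(4m,m)$. Put $\beta=1/\theta=(3+\sqrt{11})/2$. Since $\beta<4$, Proposition 4.3 gives
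$$\begin{aligned}
r(4m,m)&=\binom{m+2}2+\sum_{\substack{2\le k<\beta m\\ k\ \text{even}}}q(k,m)\\
&=\frac{m^3}2\int_0^\beta(1+6x-2x^2)\,dx+O(m^2)\\
&=\Big(3+\frac{11\sqrt{11}}{12}\Big)m^3+O(m^2).
\end{aligned}\tag{7.4}$$
This is (1.2.2). By Lemma 4.7, the unit circle is a natural boundary for $\sum r(4m,m)\,t^m$. It is therefore also a natural boundary for $H_{\ker X}(t)=\sum r(4m,m)\,t^{21m}$. ∎
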